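\documentclass[11pt,english]{smfart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{conjecture}[theorem]{\bf Conjecture}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{Theorem}{\bf Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\p{\mathbb{P}}
\def\K{\mathbf{K}}
\def\hh{\widehat{h}_f}
\def\hcrit{h_{\mathrm{crit}}}
\def\gen{\mathsf{g}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title{The dynamical Lehmer problem over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Le probl\`eme de Lehmer dynamique sur les corps de fonctions}

\begin{document}

\begin{abstract}
Let $f$ be a rational map of degree $d\geq2$ over a function field of characteristic zero. By the geometric Northcott property, the positive values of its canonical height are bounded away from zero on each finite extension. The dynamical Lehmer conjecture predicts a bound $c/D$ on an extension of degree $D$. We prove the bound $D^{-(2d-2)-o(1)}$ for every $f$. When a single critical point has positive height, as in the family $z^d+\lambda$, we obtain $D^{-1-o(1)}$, and this exponent is optimal. For points which generate a Galois extension, we prove the conjecture itself, for all maps other than flexible Latt\`es maps.

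The proof compares two asymptotically sharp estimates for the genus of a curve of small height. One comes from non-archimedean potential theory, the other from the Milnor--Wood inequality for braid groups.
\end{abstract}

\begin{altabstract}
Soit $f$ une fraction rationnelle de degr\'e $d\geq2$ sur un corps de fonctions de caract\'eristique nulle. Nous montrons que la hauteur canonique d'un point de degr\'e $D$ est nulle ou minor\'ee par $D^{-(2d-2)-o(1)}$, et par $D^{-1-o(1)}$ lorsqu'un seul point critique est de hauteur non nulle. Hors du cas des exemples de Latt\`es flexibles, nous d\'emontrons la conjecture de Lehmer dynamique pour les points qui engendrent une extension galoisienne.
\end{altabstract}

\maketitle

\section{Introduction}

\subsection{Canonical height and the Northcott property}

Let $\mathcal{B}$ be a smooth connected complex projective curve and let $\K:=\C(\mathcal{B})$. A finite extension of $\K$ is the function field of a branched cover $\mathcal{C}\to\mathcal{B}$. A point of $\p^1$ defined over this extension is a morphism $x:\mathcal{C}\to\p^1$, and its Weil height is $h(x):=\deg(x)/\deg(\mathcal{C}\to\mathcal{B})$.

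Fix $f\in\K(z)$ of degree $d\geq2$, that is, an algebraic family of rational maps parametrized by $\mathcal{B}$. Its \emph{canonical height} \cite{CS} is
\[\hh:=\lim_{n\to\infty}d^{-n}\,h\circ f^n .\]
It satisfies $\hh\circ f=d\,\hh$ and $\hh=h+O(1)$ on $\p^1(\bar\K)$.

Suppose $f$ is not isotrivial. Benedetto \cite{Benedetto} for polynomials, and Baker \cite{Baker2} in general, proved that $\hh$ vanishes only at preperiodic points and that its positive values on any given finite extension of $\K$ stay away from $0$. DeMarco \cite{DeMarco2} linked the vanishing of the height to dynamical stability. Gauthier and Vigny \cite{GV} described the points of height zero for polarized endomorphisms in any dimension, and Y.~Zhang \cite{Zhang} obtained a height gap in that setting.

Gauthier and Vigny also gave the height a geometric meaning. Let $\Gamma_x\subset\mathcal{B}\times\p^1$ be the irreducible curve defined by $x\in\p^1(\bar\K)$, and let $\widehat{T}_f$ be the fibered Green current of the family. Then
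\begin{equation}\label{eq:mass}
[\K(x):\K]\cdot\hh(x)=\int[\Gamma_x]\wedge\widehat{T}_f ,
\end{equation}
see \cite[Theorem B]{GV}. The right-hand side is the total mass of the bifurcation measure of the marked point $x$.

\subsection{The dynamical Lehmer problem}

The gap provided by the Northcott property depends on the extension, and the central quantitative question is how fast it closes. If $\hh(y)>0$ with $y\in\p^1(\K)$ and $f^n(x)=y$, then $x$ has degree at most $d^n$ and height $d^{-n}\hh(y)$. The following function field form of \cite[Conjecture 3.25]{Silverman1} says that one can do no better.

\begin{conjecture}[dynamical Lehmer]\label{conj}
There is $c>0$ such that every $x\in\p^1(\bar\K)$ with $\hh(x)>0$ satisfies $\hh(x)\geq c/[\K(x):\K]$.
\end{conjecture}

In view of \eqref{eq:mass}, this means that a marked point which bifurcates carries a definite amount of bifurcation, on whichever cover of $\mathcal{B}$ it is defined.

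Write $D:=[\K(x):\K]$. Over number fields, the case of $z^2$ is Lehmer's original problem. Dobrowolski \cite{Dobrowolski} proved the bound $D^{-1-o(1)}$, and Amoroso and David \cite{AD} settled the case where $x$ generates a Galois extension. For maps unrelated to algebraic groups little is known. Habegger and Schmidt \cite{HaS} obtained $c/D^2$ for certain post-critically finite unicritical polynomials.

Over function fields the conjecture is trivial for isotrivial maps. For Latt\`es maps the bound $c/D^2$ comes from the theory of elliptic curves \cite{HiS,Silverman2}. For the remaining maps, including $z^2+\lambda$ over $\C(\lambda)$, we know of no polynomial lower bound in the literature. Related recent work concerns uniform boundedness: see Looper \cite{Looper} and Doyle and Poonen \cite{DP} for unicritical polynomials, and Ji and Xie \cite{JX} for the growth of the genus and of the gonality along sequences of small curves.

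\subsection{Main results}

For a critical point $c\in\p^1(\bar\K)$ of $f$, with local degree $e_c$, set
\[\beta_c:=(e_c-1)\,\hh(c),\qquad \hcrit(f):=\sum_c\beta_c .\]
By the theorems of Baker \cite{Baker2} and McMullen \cite{McMullen}, $\hcrit(f)>0$ unless $f$ is isotrivial or a flexible Latt\`es map. When $\hcrit(f)>0$, we let
\[\kappa(f):=\frac{\hcrit(f)}{\max_c\beta_c}.\]
This number is at least $1$, and at most the number of critical points of positive height.

\begin{Theorem}\label{tm:A}
Assume $\hcrit(f)>0$. There is $C>0$ such that every point $x\in\p^1(\bar\K)$ of degree $D$ over $\K$ with $\hh(x)>0$ satisfies
\[\hh(x)\geq D^{-\kappa(f)}\exp\left(-C(\log 2D)^{4/5}\right).\]
\end{Theorem}

\begin{corollary}\label{cor:all}
Let $f\in\K(z)$ be any rational map of degree $d\geq2$ and let $\varepsilon>0$. There is $c>0$ such that every point $x$ of degree $D$ with $\hh(x)>0$ satisfies
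\[\hh(x)\geq c\,D^{-\theta-\varepsilon},\qquad\text{where }\theta=2d-2 .\]
If $f$ is a polynomial, one can take $\theta=d-1$. If exactly one critical point has positive height, one can take $\theta=1$.
\end{corollary}

The last case gives Conjecture~\ref{conj} up to a factor $D^\varepsilon$ for all maps $z^d+a$ with $a\in\K\setminus\C$. It also covers every non-isotrivial family of quadratic rational maps, or of cubic polynomials, with a simple persistently periodic critical point. In the Galois case there is no loss, whatever the critical points do.

\begin{Theorem}\label{tm:B}
Assume $\hcrit(f)>0$. There is $c>0$ such that $\hh(x)\geq c/[\K(x):\K]$ for every $x\in\p^1(\bar\K)$ such that $\hh(x)>0$ and $\K(x)/\K$ is Galois.
\end{Theorem}

Both theorems rest on a comparison between height and genus.

\begin{Theorem}\label{tm:C}
There is $C>0$, depending only on $f$, with the following properties. Let $\mathcal{C}\to\mathcal{B}$ be a branched cover of degree $D$ and genus $\gen$, and let $x\in\p^1(\C(\mathcal{C}))$ satisfy $\hh(x)>0$.
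\begin{enumerate}
\item If $c\in\p^1(\K)$ is a critical point and $\hh(x)\leq d^{-N}$ for an integer $N\geq2$, then
\[\frac{2\gen}{D}\geq\beta_c\,N-CN^{3/4}\log N .\]
\item If $\C(\mathcal{C})=\K(x)$ and $\hh(x)\leq1/D$, then
\[\frac{2\gen}{D}\leq\hcrit(f)\log_dD+C(\log2D)^{4/5}.\]
\end{enumerate}
\end{Theorem}

Neither main term can be improved. Take $f=z^2+\lambda$, so that $\beta_0=\hcrit(f)=1/2$, and let $f^N(x)=a$ for a general constant $a$. Then $D=2^N$, $\hh(x)=2^{-N-1}$ and $\gen=(N-3)2^{N-2}+1$, see \cite{Preimages}.

The first inequality also gives a form of Baker's gap over infinite extensions.

\begin{corollary}\label{cor:unramified}
Assume $\hcrit(f)>0$ and let $S\subset\mathcal{B}$ be finite. The positive values of $\hh$ on the maximal extension of $\K$ unramified outside $S$ are bounded away from $0$.
\end{corollary}

\begin{remark}\normalfont
\begin{enumerate}
\item We do not prove Conjecture~\ref{conj} for all points. A subpolynomial factor is lost when $\kappa(f)=1$, and the exponent exceeds $1$ when several critical points have positive height. The method is one-dimensional, and it does not address the geometric dynamical Bogomolov conjecture of \cite{GV}.
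\item Theorems~\ref{tm:A} and~\ref{tm:B} hold over the function field of any polarized normal projective variety over an algebraically closed field of characteristic zero. Restriction to the generic complete intersection curve preserves heights up to a fixed factor \cite{Gubler} and does not increase degrees. The Lefschetz principle then reduces to the field of constants $\C$.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proof}

Suppose $\hh(x)\leq d^{-N}$ and view $x_j:=f^j(x)$, $0\leq j\leq N$, as maps $\mathcal{C}\to\p^1$. Each of them meets the critical point $c$ about $\hh(c)D$ times. At such a point of $\mathcal{C}$, the next map $x_{j+1}$ is tangent to the critical value $f(c)$. Moreover the $x_j$ have small height, so they seldom meet one another. If they were constant, the Riemann--Hurwitz formula for $f(c):\mathcal{C}\to\p^1$ would bound the total number of tangencies by $2\gen+O(D)$, and Theorem~\ref{tm:C}(1) would follow.

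We thus need a Riemann--Hurwitz inequality with moving targets. Yamanoi's second main theorem \cite{Yamanoi} is of this kind, but here the number of targets tends to infinity and the error must be small in comparison. We obtain a uniform inequality in \S\ref{sec:braids} by applying the Milnor--Wood inequality \cite{Wood} to the braid traced by the $x_j$. The Milnor--Wood inequality was used in the same spirit to prove the geometric Szpiro inequality \cite{ABKP}, and to bound the self-intersection of sections of surface bundles, see \cite{BKM}. The idea of controlling small orbits by an $abc$-type inequality appears in \cite{Looper}.

The errors are handled in \S\ref{sec:green} by the positivity of the Arakelov--Green function. This follows the averaging method of Hindry and Silverman \cite{HiS} and Baker \cite{Baker1}, with the regularization of Favre and Rivera-Letelier \cite{FRL}. For Theorem~\ref{tm:C}(2), we regularize each conjugate of $x$ at its own dynamical scale. The Lyapunov exponents then appear as the leading coefficient, and their sum over all places is $\hcrit(f)$.

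\subsection{Notations and conventions}

For $v\in\mathcal{B}$, we let $|\cdot|_v:=\exp(-\ord_v)$, and we let $\C_v$ be a completed algebraic closure of the completion of $\K$ at $v$. We use the maximum norm on vectors and on the coefficients of polynomials. If $X,Y\in\C_v^2$ lift $x,y\in\p^1(\C_v)$, we set
\[\delta_v(x,y):=-\log\frac{|X\wedge Y|_v}{\|X\|_v\|Y\|_v}\in[0,+\infty].\]
It satisfies $\delta_v(x,z)\geq\min(\delta_v(x,y),\delta_v(y,z))$. The \emph{disc of depth $r>0$} about $x$ is the set $\{y:\delta_v(x,y)\geq r\}$. We often omit the index $v$.

Let $\K'=\C(\mathcal{C})$ have degree $D$ over $\K$, and let $\phi$ be a local quantity attached to some points of $\p^1(\K')$. We write $\langle\phi\rangle_v$ for its average over the $D$ embeddings $\K'\to\C_v$ above $\K$, and we put $\langle\phi\rangle:=\sum_v\langle\phi\rangle_v$. A point $w\in\mathcal{C}$ above $v$, with ramification index $e_w$, corresponds to $e_w$ of these embeddings. For each of them, $\delta_w(x,y):=e_w\delta_v(x,y)$ is the intersection multiplicity above $w$ of the graphs of $x,y:\mathcal{C}\to\p^1$. Hence, for $x\neq y$,
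\[D\,\langle\delta(x,y)\rangle=\sum_{w\in\mathcal{C}}\delta_w(x,y)=\deg x+\deg y .\]

We write $s^+:=\max(s,0)$. The letter $C$ stands for positive constants which may change from line to line. They never depend on $\mathcal{C}$ or on the points under consideration.

\section{Green functions and points of small height}\label{sec:green}

\subsection{The Arakelov--Green function}

Choose a homogeneous lift $F$ of $f$ with coefficients in $\K$. Fix a finite set $\Sigma\subset\mathcal{B}$, with at least three elements, outside of which $\|F\|_v=\|\det DF\|_v=|\Res F|_v=1$. For a real number $s$, we write
\[s_v:=s\ \text{ if }v\in\Sigma,\qquad s_v:=0\ \text{ otherwise.}\]
This convention applies to the letters $A$, $M$ and $r$ below.

Let $G_v(X):=\lim_nd^{-n}\log\|F^n(X)\|_v$ and
\[\gamma_v(x):=G_v(X)-\log\|X\|_v-\frac{\log|\Res F|_v}{2d(d-1)} .\]
The function $\gamma_v$ is bounded, and it vanishes for $v\notin\Sigma$. The \emph{Arakelov--Green function} and its truncation at depth $r$ are
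\begin{align*}
g_v(x,y)&:=\delta_v(x,y)+\gamma_v(x)+\gamma_v(y),\\
g_v^{r}(x,y)&:=\min(\delta_v(x,y),r)+\gamma_v(x)+\gamma_v(y).
\end{align*}
By the product formula,
\begin{equation}\label{eq:product}
\langle g(x,y)\rangle=\hh(x)+\hh(y)\qquad\text{for }x\neq y\text{ in }\p^1(\bar\K).
\end{equation}

We use the following standard facts, see \cite[Chapters 8 and 10]{BR} and \cite[\S4]{FRL}. The function $\gamma_v$ extends continuously to the Berkovich projective line. If $\xi,\xi'$ are the Berkovich points of the discs of depths $r,r'$ about $x,x'$, then
\begin{equation}\label{eq:berk}
g_v(\xi,\xi')=\min(\delta_v(x,x'),r,r')+\gamma_v(\xi)+\gamma_v(\xi').
\end{equation}
The equilibrium measure $\mu_v$ satisfies $\int g_v(x,\cdot)\,d\mu_v=0$. Finally, the kernel $g_v$ is \emph{positive semi-definite} on the points $\xi$ as above. Indeed, for $\nu=\sum a_i[\xi_i]$ with $a_i\in\R$, the sum $\sum a_ia_jg_v(\xi_i,\xi_j)$ is the energy of the measure $\nu-(\sum a_i)\mu_v$, which has mass zero.

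\begin{lemma}\label{lm:lipschitz}
There is $A\geq1$ such that the following hold for every $v$, all $x,y\in\p^1(\C_v)$ and every critical point $c$.
\begin{enumerate}
\item $\delta(f(x),f(y))\geq\delta(x,y)+\min(\delta(x,c),\delta(y,c))-A_v\geq\delta(x,y)-A_v$.
\item $\delta(f(x),f(c))\geq e_c\,\delta(x,c)-A_v$.
\item If $\delta(f^j(x),f^j(y))\geq A$ for $0\leq j<n$, then $|\gamma(x)-\gamma(y)|\leq Cd^{-n}$. In particular, $|\gamma(x)-\gamma(y)|\leq Cd^{-\delta(x,y)/A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scaling $F$ does not change $\gamma_v$, so we may assume $\|F\|_v=1$. Put $R:=|\Res F|_v$, which equals $1$ for $v\notin\Sigma$. Then $R\leq\|F(X)\|\leq1$ for every unit vector $X$. We choose $A\geq1$ larger than $-2\log R$ for all $v\in\Sigma$.

Let $X,Y,Z$ be unit lifts of $x,y,c$, and write
\[F(X)\wedge F(Y)=(X\wedge Y)\,Q(X,Y).\]
The polynomial $Q$ is bihomogeneous with integral coefficients, and $Q(X,X)=\frac1d\det DF(X)$. So $Q$ vanishes when both of its arguments are proportional to $Z$, and therefore $|Q(X,Y)|\leq\max(|X\wedge Z|,|Y\wedge Z|)$. This gives (1). By Gauss's lemma, $F(X)\wedge F(Z)$ is the product of $(X\wedge Z)^{e_c}$ with a form in $X$ having integral coefficients. This gives (2).

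Up to a constant, $\gamma=\sum_{j\geq0}d^{-j}u\circ f^j$, where $u(x):=\frac1d\log\|F(X)\|$ for a unit lift $X$. We have $\|F(X)\|=\|F(Y)\|$ as soon as $\|X-Y\|<R$, so $u(x)=u(y)$ when $\delta(x,y)\geq A$. The first part of (3) follows. For the second, apply (1) and take $n=\lfloor\delta(x,y)/A\rfloor$.
\end{proof}

The next lemma refines the Lipschitz estimate. We list the critical points with multiplicity as $c_1,\ldots,c_{2d-2}$.

\begin{lemma}\label{lm:derivative}
There are numbers $L_v\geq0$, for $v\in\Sigma$, with sum $\hcrit(f)$, and a constant $C_1$, with the following property. If $v\in\Sigma$, $M\geq2A$ and $\delta(x,y)\geq M$, then $\delta(f(x),f(y))\geq\delta(x,y)-\phi_M(x)$, where
\[\phi_M(x):=L_v-\sum_{i=1}^{2d-2}g^M(x,c_i)+2\gamma(f(x))-2\gamma(x)+C_1d^{-M/A}.\]
\end{lemma}

\begin{proof}
Factor $\det DF(X)=\prod_i(X\wedge Z_i)$ over $\bar\K$. As in DeMarco's formula \cite{DeMarco1}, put
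\[L_v:=\sum_iG_v(Z_i)-\frac2d\log|\Res F|_v .\]
This number does not depend on the factorization and it vanishes for $v\notin\Sigma$. The product formula gives $\sum_vL_v=\hcrit(f)$.

The chord derivative of $f$ is $f^\#(z)=|\det DF(Z)|\,\|Z\|^2/\|F(Z)\|^2$, where $Z$ lifts $z$. Using $G\circ F=d\,G$, we find
\begin{equation}\label{eq:derivative}
\log f^\#(z)=L_v-\sum_ig(z,c_i)+2\gamma(f(z))-2\gamma(z).
\end{equation}
Integrating against $\mu_v$ shows that $L_v$ is the Lyapunov exponent of $f$ at $v$. It is the rate of growth of the complex Lyapunov exponent of $f_\lambda$ as $\lambda\to v$, so it is non-negative \cite[Theorem C]{Favre}.

Let $\Delta$ be the disc of depth $M$ about $x$. For $z\in\Delta$ we have $\delta(z,c_i)\geq\min(\delta(x,c_i),M)$. By Lemma~\ref{lm:lipschitz}, $\gamma$ and $\gamma\circ f$ vary by at most $Cd^{-M/A}$ on $\Delta$. Hence \eqref{eq:derivative} gives $\log f^\#\leq\phi_M(x)$ on $\Delta$, for a suitable $C_1$.

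After isometric changes of coordinates at the source and at the target, $x=f(x)=0$, and $f$ maps $\Delta$ into the open unit disc. There $f(z)=\sum_{n\geq1}a_nz^n$ and $f^\#=|f'|$. Since $|n|_v=1$ for all $n\geq1$, we get $|f(y)|\leq|y|\sup_\Delta|f'|$ for $y\in\Delta$, as required.
\end{proof}

\subsection{The energy of a finite set}

\begin{lemma}\label{lm:local}
Let $v\in\Sigma$, let $x_1,\ldots,x_n\in\p^1(\C_v)$ be distinct, and let $r_1,\ldots,r_n>0$. Assume that $\gamma$ varies by at most $\eta$ on the disc of depth $r_i$ about $x_i$, for every $i$. Let $\xi_i$ be the Berkovich point of this disc, and let $\mathcal{E}:=\sum_{i,j}g(\xi_i,\xi_j)\geq0$. Then
\[\sum_{i\neq j}g(x_i,x_j)\geq\mathcal{E}+\sum_{i\neq j}\bigl(\delta(x_i,x_j)-\min(r_i,r_j)\bigr)^+-\sum_ir_i-Cn-2n^2\eta .\]
\end{lemma}

\begin{proof}
The point $\xi_i$ lies in the closure of its disc, so $|\gamma(\xi_i)-\gamma(x_i)|\leq\eta$. By \eqref{eq:berk}, for $i\neq j$,
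\[g(x_i,x_j)\geq g(\xi_i,\xi_j)+\bigl(\delta(x_i,x_j)-\min(r_i,r_j)\bigr)^+-2\eta .\]
It remains to sum these inequalities and to note that $g(\xi_i,\xi_i)\leq r_i+C$.
\end{proof}

\begin{lemma}\label{lm:global}
Fix $H>0$. Let $x_1,\ldots,x_n\in\p^1(\K')$ be distinct points with $\sum_i\hh(x_i)\leq H$, and let $r\geq\max(1,A\log_dn)$. With constants depending only on $f$ and $H$, we have:
\begin{enumerate}
\item $\displaystyle\Bigl\langle\sum_{i\neq j}\bigl(\delta(x_i,x_j)-r_v\bigr)^+\Bigr\rangle\leq Cnr$;
\item $\displaystyle\Bigl\langle\Bigl|\sum_ig^{r}(x_i,y)\Bigr|\Bigr\rangle_v\leq Cr\sqrt n$ for all $v\in\Sigma$ and $y\in\p^1(\C_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:product}, $\langle\sum_{i\neq j}g(x_i,x_j)\rangle\leq2nH$. Outside $\Sigma$ we have $g=\delta$. For $v\in\Sigma$ we apply Lemma~\ref{lm:local} with all depths equal to $r$, and Lemma~\ref{lm:lipschitz}(3) allows us to take $\eta=C/n$. Summing over all places gives
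\[\sum_{v\in\Sigma}\langle\mathcal{E}\rangle_v+\Bigl\langle\sum_{i\neq j}\bigl(\delta(x_i,x_j)-r_v\bigr)^+\Bigr\rangle\leq Cnr .\]
All terms on the left are non-negative, which proves (1).

Let $\xi$ be the Berkovich point of the disc of depth $r$ about $y$. Then $|g^r(x_i,y)-g(\xi_i,\xi)|\leq C/n$ and $g(\xi,\xi)\leq Cr$. The Cauchy--Schwarz inequality for the kernel $g$ yields
\[\Bigl|\sum_ig^r(x_i,y)\Bigr|\leq C\sqrt{r\mathcal{E}}+C .\]
Since $\langle\sqrt{\mathcal{E}}\rangle_v\leq\langle\mathcal{E}\rangle_v^{1/2}\leq C\sqrt{nr}$, we obtain (2).
\end{proof}

\section{A height inequality for braids}\label{sec:braids}

There is no dynamics in this section. The curve $\mathcal{C}$ is any smooth connected complex projective curve, of genus $\gen$.

\subsection{The twist number}

Let $n\geq2$. The braid group $B_n$ is the fundamental group of the space of $n$-point subsets of $\C$. It is also the mapping class group, relative to the boundary, of a closed disc with $n$ punctures. We denote the full twist by $\Theta\in B_n$; it is central.

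The Nielsen--Thurston construction provides an action of $B_n$ on $\R$ by increasing homeomorphisms, in which $\Theta$ is the translation by $1$, see \cite{SW,Malyutin}. The line $\R$ is the boundary of the universal cover of the punctured disc, with the closure of one boundary line removed. Call a braid \emph{split} if it fixes pointwise an arc which has its ends on the boundary of the disc and has punctures on both sides. A lift of such an arc provides a fixed point in $\R$.

The translation number $\tau:B_n\to\R$ of this action is called the twist number, or the fractional Dehn twist coefficient. It has the usual properties of translation numbers, see \cite{Malyutin} and \cite[Chapter 2]{Calegari}:
\begin{enumerate}
\item[(a)] $\tau$ is invariant under conjugacy, and $\tau(\alpha^{-1})=-\tau(\alpha)$;
\item[(b)] $|\tau(\alpha\alpha')-\tau(\alpha)-\tau(\alpha')|\leq1$;
\item[(c)] $\tau(\Theta^k\alpha)=k$ if $\alpha$ is split and $k\in\mathbb{Z}$.
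\end{enumerate}
What matters for us is that the bound in (b) does not depend on $n$.

\subsection{A Riemann--Hurwitz inequality with moving targets}

\begin{proposition}\label{prop:braid}
Let $z_1,\ldots,z_n\in\C(\mathcal{C})$, with $n\geq2$. Let $S\subset\mathcal{C}$ be a finite set with $\#S\geq3$, outside of which the $z_i$ are holomorphic and take pairwise distinct values. Then
\[\sum_{w\in S}\max_{i\neq j}\bigl(-\ord_w(z_i-z_j)\bigr)\leq2\gen-2+\#S .\]
\end{proposition}

For $(z_1,z_2,z_3)=(0,1,u)$, this is the Mason--Stothers inequality.

\begin{proof}
The functions $z_i$ define a monodromy representation $\pi_1(\mathcal{C}\setminus S)\to B_n$. By (a), every oriented closed curve in $\mathcal{C}\setminus S$ has a well-defined twist number. Let $\tau_w$ be that of a small positive circle about $w\in S$.

Remove small discs about the points of $S$, and cut the remaining surface into $2\gen-2+\#S$ pairs of pants. The three oriented boundary curves of a pair of pants are represented by loops whose product is trivial. By (a) and (b), the sum of their twist numbers has absolute value at most $1$. When we add over all pairs of pants, each cutting curve occurs twice with opposite orientations. Hence
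\[\Bigl|\sum_{w\in S}\tau_w\Bigr|\leq2\gen-2+\#S .\]

We now compute $\tau_w$. Let $s$ be a local coordinate at $w$ and let $k:=\min_{i\neq j}\ord_w(z_i-z_j)$. Write $z_i=z_1+s^k\zeta_i$. The functions $\zeta_i$ are holomorphic at $w$, and the values $\zeta_i(w)$ are not all equal.

A common translation does not change the free homotopy class of a loop of configurations, and multiplication by $s^k$ adds $k$ full twists. So the monodromy about $w$ is conjugate to $\Theta^k\alpha$, where $\alpha$ is the braid traced by the $\zeta_i$ on a small circle. On that circle, the $\zeta_i$ stay in small disjoint discs centered at the distinct values among the $\zeta_i(w)$. There are at least two such discs, so $\alpha$ is split. By (c), $\tau_w=k$.
\end{proof}

\begin{corollary}\label{cor:RH}
Let $z_1,\ldots,z_n\in\C(\mathcal{C})$, with $n\geq2$. Let $S_0\subset\mathcal{C}$ be a finite set with $\#S_0\geq3$, outside of which the maps $z_i:\mathcal{C}\to\p^1$ take pairwise distinct values. Let $\pi_w:=\max_i\delta_w(z_i,\infty)$ be the largest order of a pole at $w$. Then
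\[\sum_{w\in\mathcal{C}}(\pi_w-1)^+\leq2\gen-2+\#S_0+\deg z_1+\deg z_2 .\]
\end{corollary}

\begin{proof}
Let $S:=S_0\cup\{w:\pi_w>0\}$ and $\omega_w:=\max_{i\neq j}(-\ord_w(z_i-z_j))$. We claim that
\[\omega_w\geq\pi_w-\delta_w(z_1,z_2)\qquad\text{for all }w .\]
This is clear if $\omega_w\geq\pi_w$. Otherwise, all the $z_i$ have a pole of order exactly $\pi_w$ at $w$, or $\pi_w=0$. In both cases
\[\delta_w(z_1,z_2)=\ord_w(z_1-z_2)+2\pi_w\geq-\omega_w+\pi_w ,\]
which proves the claim.

Now $\omega_w=0$ outside $S$, and $\sum_w\delta_w(z_1,z_2)=\deg z_1+\deg z_2$. Proposition~\ref{prop:braid} thus gives
\[\sum_w\pi_w\leq2\gen-2+\#S_0+\#\{w:\pi_w>0\}+\deg z_1+\deg z_2,\]
and the corollary follows.
\end{proof}

\section{The genus of a small curve}

In this section, $\mathcal{C}\to\mathcal{B}$ is a branched cover of degree $D$ and genus $\gen$, and $\K':=\C(\mathcal{C})$.

\subsection{The lower bound}

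We allow several orbits, in view of Theorem~\ref{tm:B}. Theorem~\ref{tm:C}(1) is the case $a=1$ of the next statement. Indeed, the iterates of a point of positive height are distinct, and there is nothing to prove when $\beta_c=0$.

\begin{proposition}\label{prop:lower}
Let $c\in\p^1(\K)$ be a critical point with $\hh(c)>0$, and let $a\geq1$. There is $C>0$, depending only on $f$ and $a$, with the following property. Let $N\geq2$ and $y_1,\ldots,y_a\in\p^1(\K')$. Assume that the points $f^j(y_i)$, for $1\leq i\leq a$ and $0\leq j\leq N$, are pairwise distinct and have canonical height at most $1$. Then
\[a\,\beta_c\,N\leq\frac{2\gen}{D}+CN^{3/4}\log N .\]
\end{proposition}

\begin{proof}
We conjugate $f$ by an element of $\mathrm{PGL}_2(\K)$ so that $f(c)=\infty$, and we apply \S\ref{sec:green} to the resulting map. We may assume that $N$ is large. Set
\[M:=N^{1/4},\qquad P:=\lfloor M/2A\rfloor,\qquad r:=A\log_d\bigl(a(N+1)\bigr),\qquad n:=a(N-P).\]
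For large $N$ we have $r+PA\leq M$, $P\geq M/4A$ and $d^{-P}<\hh(c)$.

Number the points as $x_{aj+i-1}:=f^j(y_i)$. The indices run over $0\leq p<a(N+1)$, and $f(x_p)=x_{p+a}$ for $p<aN$. The sum of all the heights is at most $2a$. If $p<n+a$, then $\hh(x_p)\leq d^{-P}$, so $x_p$ is neither $c$ nor $\infty$.

\medskip

\noindent\textbf{Step 1. The points seldom meet.} For each place and each embedding, let $\rho_0:=0$ and $\rho_p:=\max_{q<p}\delta(x_q,x_p)$. Lemma~\ref{lm:global}(1) gives
\begin{equation}\label{eq:rho}
\Bigl\langle\sum_p(\rho_p-r_v)^+\Bigr\rangle\leq CN\log N .
\end{equation}
Let $S_0$ be the set of points of $\mathcal{C}$ which lie above $\Sigma$, or at which two of the $x_p$ with $p<n+a$ take the same value. Suppose that $w$ does not lie above $\Sigma$ and that $x_q(w)=x_p(w)$ with $q<p<n+a$. By Lemma~\ref{lm:lipschitz}(1), $x_{q+ka}(w)=x_{p+ka}(w)$ for $0\leq k\leq P$. So $w$ contributes at least $P/D$ to the left-hand side of \eqref{eq:rho}. Therefore
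\begin{equation}\label{eq:S0}
\#S_0\leq CDN^{3/4}\log N .
\end{equation}

\noindent\textbf{Step 2. Different points meet $c$ at different places.} For $0\leq p<n$, put $\ell_p:=\delta(x_p,c)$ and $m_p:=\min(\ell_p,\rho_p)$. Put $m_p:=0$ for all other integers $p$. We claim that
\begin{equation}\label{eq:recursion}
\rho_{p+a}\geq\rho_p+m_p-A_v\qquad\text{for }0\leq p<aN .
\end{equation}
This is trivial for $p=0$. Otherwise choose $q<p$ with $\delta(x_q,x_p)=\rho_p$. Both $\delta(x_p,c)$ and $\delta(x_q,c)$ are at least $m_p$, and \eqref{eq:recursion} follows from Lemma~\ref{lm:lipschitz}(1).

Iterating \eqref{eq:recursion} gives $\rho_p\geq\sum_{k=1}^Pm_{p-ka}-PA_v$ for every $p<a(N+1)$. Since $M_v-PA_v\geq r_v$, this implies
\[\sum_{k=1}^P(m_{p-ka}-M_v)^+\leq(\rho_p-r_v)^+ .\]
We sum over $p$. Each index $0\leq q<n$ then occurs $P$ times on the left, so \eqref{eq:rho} yields
\begin{equation}\label{eq:overlap}
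\Bigl\langle\sum_{p<n}(m_p-M_v)^+\Bigr\rangle\leq CN^{3/4}\log N .
\end{equation}

Any non-negative numbers $b_0,\ldots,b_{n-1}$ satisfy
\[\sum_pb_p-\max_pb_p=\sum_{p\geq1}\min\Bigl(b_p,\max_{q<p}b_q\Bigr).\]
We apply this to $b_p:=(\ell_p-M_v)^+$. The ultrametric inequality gives $\min(\ell_p,\max_{q<p}\ell_q)\leq m_p$, whence
\begin{equation}\label{eq:max}
\max_{p<n}\ell_p\geq\sum_{p<n}(\ell_p-M_v)^+-\sum_{p<n}(m_p-M_v)^+ .
\end{equation}

For $v\notin\Sigma$ we have $g(x_p,c)=\ell_p$, and for $v\in\Sigma$ we have $g(x_p,c)=(\ell_p-M)^++g^M(x_p,c)$. By \eqref{eq:product} and Lemma~\ref{lm:global}(2), applied with depth $M$,
\[\Bigl\langle\sum_{p<n}(\ell_p-M_v)^+\Bigr\rangle\geq n\,\hh(c)-CM\sqrt n .\]
Combining this with \eqref{eq:overlap} and \eqref{eq:max}, we get
\begin{equation}\label{eq:crossings}
\Bigl\langle\max_{p<n}\ell_p\Bigr\rangle\geq aN\,\hh(c)-CN^{3/4}\log N .
\end{equation}

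\noindent\textbf{Step 3. Counting multiple poles.} We apply Corollary~\ref{cor:RH} to the set $S_0$ and to the functions $x_{p+a}=f(x_p)$, for $0\leq p<n$. Their canonical heights are at most $1$, so their degrees are at most $CD$. With \eqref{eq:S0}, we obtain
\begin{equation}\label{eq:poles}
\sum_w(\pi_w-1)^+\leq2\gen+CDN^{3/4}\log N .
\end{equation}
For $w$ above $v$, let $\nu_w:=\max_{p<n}\delta_w(x_p,c)$. Since $f(c)=\infty$, Lemma~\ref{lm:lipschitz}(2) gives $\pi_w\geq e_c\nu_w-e_wA_v$. As $\nu_w$ is a non-negative integer, it follows that
\[(\pi_w-1)^+\geq(e_c-1)\,\nu_w-e_wA_v .\]
Finally, $\sum_w\nu_w=D\langle\max_{p<n}\ell_p\rangle$ and $\sum_we_wA_v=AD\,\#\Sigma$. The proposition follows from \eqref{eq:crossings} and \eqref{eq:poles}.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{tm:C}(2)]
Here $\K'=\K(x)$ and $0<\hh(x)\leq1/D$. Set
\[T:=\lfloor\log_dD\rfloor+1,\qquad M:=A(2+\log_dT),\qquad x_j:=f^j(x).\]
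The points $x_0,\ldots,x_{T-1}$ are distinct, and the sum of their heights is at most $2$.

\medskip

\noindent\textbf{Step 1. A disc about each conjugate.} Fix $v\in\Sigma$ and an embedding $\sigma:\K'\to\C_v$. With the function $\phi_M$ of Lemma~\ref{lm:derivative}, define
\[R_\sigma:=M+\max_{0\leq s\leq T}\ \sum_{j<s}\phi_M(\sigma x_j)\ \geq M .\]
Suppose $\delta(y,\sigma x)\geq R_\sigma$. By that lemma and induction on $s\leq T$,
\[\delta(f^s(y),\sigma x_s)\geq R_\sigma-\sum_{j<s}\phi_M(\sigma x_j)\geq M .\]
By Lemma~\ref{lm:lipschitz}(3), $\gamma$ varies by at most $Cd^{-T}\leq C/D$ on the disc of depth $R_\sigma$ about $\sigma x$. The $D$ points $\sigma x$ are distinct, so Lemma~\ref{lm:local} gives
\begin{equation}\label{eq:fekete}
\sum_{\sigma\neq\sigma'}g_v(\sigma x,\sigma'x)\geq-\sum_\sigma R_\sigma-CD .
\end{equation}

\noindent\textbf{Step 2. The average depth.} Let $k:=\lceil\sqrt T\rceil$. Consider the intervals of integers $I=[qk,(q+1)k)$ which are contained in $[0,T)$. There are at most $T/k$ of them, and each initial segment $[0,s)$ is a union of such intervals and of fewer than $k$ further integers.

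In the sum $\sum_{j<s}\phi_M(\sigma x_j)$, the terms involving $\gamma$ telescope. Moreover $g^M\geq-C$, $L_v\geq0$ and $d^{-M/A}\leq1/T$. Hence
\[R_\sigma\leq M+TL_v+Ck+\sum_I\sum_{i=1}^{2d-2}\Bigl|\sum_{j\in I}g^M(\sigma x_j,c_i)\Bigr| .\]
We average over $\sigma$ and apply Lemma~\ref{lm:global}(2) to each interval. This gives
\begin{equation}\label{eq:depth}
\frac1D\sum_\sigma R_\sigma\leq TL_v+M+Ck+C\frac TkM\sqrt k\leq TL_v+CT^{3/4}\log2T .
\end{equation}

\noindent\textbf{Step 3. The discriminant.} Applying \eqref{eq:product} to the pairs of conjugates of $x$, we find
\[\sum_v\sum_{\sigma\neq\sigma'}g_v(\sigma x,\sigma'x)=2D(D-1)\,\hh(x)\leq2D .\]
Recall that $g_v=\delta_v$ outside $\Sigma$ and that $\sum_{v\in\Sigma}L_v=\hcrit(f)$. By \eqref{eq:fekete} and \eqref{eq:depth},
\[\sum_{v\notin\Sigma}\sum_{\sigma\neq\sigma'}\delta_v(\sigma x,\sigma'x)\leq D\left(T\hcrit(f)+CT^{3/4}\log2T\right).\]

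Let $w\in\mathcal{C}$ lie above $v$. In a suitable chart of $\p^1$, the $e_w$ conjugates of $x$ attached to $w$ are power series in an $e_w$-th root of a uniformizer at $v$, and they have the same constant term. Any two of them satisfy $\delta_v\geq1/e_w$. Therefore
\[\sum_{w|v}(e_w-1)\leq\sum_{\sigma\neq\sigma'}\delta_v(\sigma x,\sigma'x).\]
We use this for $v\notin\Sigma$, and the trivial bound $\sum_{w|v}(e_w-1)\leq D$ for $v\in\Sigma$. The Riemann--Hurwitz formula for $\mathcal{C}\to\mathcal{B}$ then gives
\[\frac{2\gen}{D}\leq T\hcrit(f)+CT^{3/4}\log2T .\]
Since $T\leq\log_dD+1$, the proof is complete.
\end{proof}

\section{Lower bounds for the canonical height}

Replacing $\K$ by a fixed finite extension $\K_1$ multiplies all heights by $[\K_1:\K]$ and leaves $\kappa(f)$ unchanged. The degree of a point does not increase. If $\K(x)/\K$ is Galois, or unramified outside a finite set $S$, then $\K_1(x)/\K_1$ is Galois, or unramified outside the preimage of $S$. We may thus assume in this section that the critical points of $f$ are defined over $\K$. When $\hcrit(f)>0$, we choose a critical point $c$ for which $\beta:=\beta_c$ is maximal, so that $\hcrit(f)=\kappa(f)\beta$.

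\subsection{Points of arbitrary degree}

\begin{proof}[Proof of Theorem~\ref{tm:A}]
Let $N:=\lfloor\log_d(1/\hh(x))\rfloor$. The result is clear if $\hh(x)>1/D$ or if $N<2$. Otherwise both parts of Theorem~\ref{tm:C} apply to the curve with function field $\K(x)$, and they give
\[\beta N\leq\hcrit(f)\log_dD+C(\log2D)^{4/5}+CN^{3/4}\log N .\]
It follows first that $N\leq C\log2D$. Substituting this into the last term, we get
\[N\leq\kappa(f)\log_dD+C(\log2D)^{4/5}.\]
We conclude because $\hh(x)>d^{-N-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
If $\hcrit(f)>0$, apply Theorem~\ref{tm:A}. The number of critical points of positive height is at most $2d-2$, and at most $d-1$ for a polynomial.

If $f$ is isotrivial, then after a finite extension and a conjugacy it has constant coefficients. In that case $\hh=h$, and $D\,\hh(x)$ is an integer.

There remains the case of a non-isotrivial flexible Latt\`es map. Such a map is not a polynomial, and all of its critical points have height zero. After a finite extension, there are an elliptic curve $E/\K$ with non-constant $j$-invariant and a map $E\to\p^1$ of degree $2$ which pulls $\hh$ back to a positive multiple of the N\'eron--Tate height. A point of degree $D$ lifts to a point of degree at most $2D$. By \cite{HiS,Silverman2}, a non-torsion point of $E$ of degree at most $2D$ has height at least $c/D^2$. This suffices, since $2\leq2d-2$.
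\end{proof}

\subsection{Galois points}

\begin{proof}[Proof of Theorem~\ref{tm:B}]
Let $a:=\lfloor\kappa(f)\rfloor+1$, so that $a\beta>\hcrit(f)$. By Theorem~\ref{tm:A}, there is $c_0\in(0,1]$ such that every point of degree less than $a$ and of positive height has height at least $c_0$.

Let $x$ be as in the statement, of degree $D$, and let $N$ be the largest integer such that $d^N\hh(x)<c_0$. Then $\hh(x)\geq c_0d^{-N-1}$. This gives the desired bound if $N<2$ or if $d^N\leq D$. So assume that $N\geq2$ and $d^N>D$; in particular $\hh(x)\leq1/D$.

The point $f^N(x)$ has positive height less than $c_0$, so it has at least $a$ conjugates. Choose conjugates $y_1,\ldots,y_a$ of $x$ whose images under $f^N$ are distinct. They lie in $\p^1(\K(x))$, because $\K(x)/\K$ is Galois. The points $f^j(y_i)$ with $j\leq N$ have height $d^j\hh(x)\leq1$. They are pairwise distinct: different values of $j$ give different heights, and for a fixed $j$ their images under $f^{N-j}$ are distinct.

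Proposition~\ref{prop:lower} and Theorem~\ref{tm:C}(2) now apply to the curve with function field $\K(x)$. Since $\log_dD<N$, they give
\[a\beta N\leq\hcrit(f)\,N+CN^{4/5}.\]
Hence $N$ is bounded independently of $x$, and $\hh(x)$ is bounded below by a positive constant.
\end{proof}

\subsection{Extensions with bounded ramification}

\begin{proof}[Proof of Corollary~\ref{cor:unramified}]
Let $\mathcal{C}\to\mathcal{B}$ have degree $D$ and genus $\gen$, and be unramified outside $S$. The Riemann--Hurwitz formula gives $2\gen/D\leq2\gen(\mathcal{B})+\#S$. If a point $x\in\p^1(\C(\mathcal{C}))$ satisfies $0<\hh(x)\leq d^{-N}$, then Theorem~\ref{tm:C}(1) bounds $N$ in terms of $f$ and $\#S$ alone.
\end{proof}

\end{document}
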